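# Magnetic dipole braking of relativistic elastic bodies

Claude

*Autonomous unpublished manuscript*

### Existence and effective dynamics on the spin-down time scale

**Abstract.** We derive the magnetic dipole braking law from the nonlinear equations of a relativistic elastic solid coupled to its own electromagnetic field in Minkowski spacetime. The body is weakly magnetized, has a free surface, and may have any shape and anisotropy. When it is gently spun up to an angular velocity of order $\varepsilon$, the solution remains smooth for a time $c\,\varepsilon^{-2}\log(1/\varepsilon)$, longer than any fixed multiple of the braking time. Throughout this interval the rotation obeys Euler's equations with the dipole radiation torque, up to an error smaller than that torque by a factor $\varepsilon$. For axisymmetric bodies we obtain the classical spin-down and alignment laws of the oblique rotator. The main tool is an inequality limiting the energy that the retarded field can feed into the vibrations of a rotating body.

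**Contents.** 1. Introduction. 2. Magnetized solids and their retarded field. 3. Energy exchange with the field in a rotating frame. 4. Long-time dynamics and the radiation torque. 5. The oblique rotator. 6. Conclusion.

## 1 Introduction

Neutron stars lose their rotation through their electromagnetic field. The basic model of this process is a magnetized body rotating obliquely in vacuum, see Deutsch [1955], Pacini [1967], Ostriker and Gunn [1969]. In Heaviside–Lorentz units with unit light speed, the model predicts
$$
I\,\dot\nu=-\frac{|\mu|^2}{6\pi}\,\nu^3\sin^2\chi ,\tag{1.1}
$$
where $\nu$ is the angular frequency, $I$ the moment of inertia, $\mu$ the magnetic moment and $\chi$ its inclination. The fields and ages commonly quoted for pulsars and magnetars are inferred from this formula.

The derivations of (1.1) prescribe a rigid rotation, compute its field, and then let the resulting torque act on the body. A relativistic body cannot spin down rigidly, so a consistent treatment has to use a deformable medium. Gay-Balmaz [2025] gives a covariant variational formulation of such electromagnetic solids, with their stress-energy-momentum tensor and junction conditions, and names neutron-star crusts and magnetars among its intended applications. We ask whether these equations have solutions that live long enough to spin down, and whether those solutions obey (1.1).

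Let $\varepsilon$ be the angular velocity, in units where the body has size one. There are three obstacles.

- (i) **Time scale.** Braking takes a time $\varepsilon^{-2}$. For a quasilinear free-boundary problem with velocities of size $\varepsilon$, standard energy estimates reach at best $\varepsilon^{-1}$.
- (ii) **Internal vibrations.** The body has infinitely many vibration modes, and no useful damping is available for them.
- (iii) **Superradiance.** The natural energy for the vibrations is the one in the rotating frame. Its flux in the radiation has no sign, so the field can amplify them.

**Results of the paper.** We treat a hyperelastic body with a weak frozen-in magnetization, set into rotation by a slowly varying force that is then removed.

- (i) *Existence through the braking time.* The solution is unique and smooth for $t\le c\,\varepsilon^{-2}\log(1/\varepsilon)$. No symmetry is assumed (Theorem 4.1).
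- (ii) *The radiation torque.* Once the force is removed, the angular velocity $\omega$ satisfies
$$
\frac{d}{dt}(\mathbb I\omega)=\frac1{6\pi}\,\mu\times\dddot\mu+O(\varepsilon^4)
$$
on this whole interval. The inertia tensor $\mathbb I$ is explicit and includes the contributions of the stress and of the near field.
- (iii) *Braking and alignment.* For axisymmetric bodies, the frequency and the inclination follow (1.1) with $\nu\cos\chi$ constant, up to errors $O(\varepsilon^2)$ and $O(\varepsilon)$ in $\nu$ and $\sin^2\chi$. This holds over times in which both change by a fixed fraction (Corollary 5.1).
- (iv) *A bound on superradiance.* The work done by the retarded field in the frame of the body is at most $O(\varepsilon^2)$ times the squared $L^2$ norm of the current, at all frequencies and without loss of derivatives (Theorem 3.1).

**Comparison with the literature.** The alignment law is due to Davis and Goldstein [1970] and Michel and Goldwire [1970]. Precession is treated by Goldreich [1970], and the inertia of the near field by Zanazzi and Lai [2015]. These works take the body to be rigid or quasi-rigid.

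The closest rigorous result is that of Kunze and Spohn [2000], who derive radiation reaction for Abraham's rigid, non-covariant charge, on times over which it is a small correction; see also Spohn [2004]. Rigid spinning spherical charges are studied by Appel and Kiessling [2001], Imaykin, Komech and Spohn [2004], and Komech and Kopylova [2023]. Long and Stuart [2009] obtain the Lorentz force for solitons of a covariant field theory. Gralla, Harte and Wald [2009] derive self-forces for general matter, assuming that suitable families of solutions exist. For relativistic elastic bodies, Beig and Wernig-Pichler [2007] and Andersson, Oliynyk and Schmidt [2016] prove existence for short times. We know of no published result that follows a deformable relativistic body through its radiative time scale.

We use several classical ideas: the splitting of the retarded field of Dirac [1938], the near-zone expansion of Darwin [1920], and the rotating-frame energy behind the instabilities of Zel'dovich [1971] and Friedman and Schutz [1978].

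**Plan of the paper.** In §2 we present the model, its local theory and its equilibrium. In §3 we prove the bound on superradiance. The main theorem is stated and proved in §4 and applied to axisymmetric bodies in §5. We conclude in §6.

## 2 Magnetized solids and their retarded field

### 2.1 Geometric setting

**World-tube and material.** The signature is $(-,+,+,+)$. The reference body $\mathcal B\subset\mathbb R^3$ is a compact connected domain with smooth boundary and outward normal $\mathsf n$. The world-tube is $(t,X)\mapsto(t,y(t,X))$, with tangent $u=(1,\dot y)$. With $v=\dot y$ and $G=\nabla y$, the relativistic right Cauchy–Green tensor is
$$
\mathbf C=G^{\mathsf T}\Big(\mathrm{Id}+\frac{v\otimes v}{1-|v|^2}\Big)G .
$$
We make two assumptions.

- **(H1)** The rest energy $W(X,\mathbf C)$ per unit reference volume is smooth. At $\mathbf C=\mathrm{Id}$ we have $W=\rho(X)>0$ and $\partial_{\mathbf C}W=0$, and $\partial_{\mathbf C}^2W$ is positive definite on symmetric matrices.
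- **(H2)** The body carries a remanent flux $b\,\mathbf i_{\mathfrak m}dX$, where $\mathfrak m$ is a smooth vector field compactly supported in the interior of $\mathcal B$ and $0<b\le1$.

We normalize $\int\rho X\,dX=0$. Let $\mathsf M$ be the spacetime 2-form obtained by transporting the remanent flux with the world-tube, so that $\mathbf i_u\mathsf M=0$. This is the usual law for hard magnetic solids (Zhao et al. [2019]).

**Action and equations.** With $F$ the Faraday 2-form, the action is
$$
\iint L(X,\dot y,\nabla y)\,dX\,dt-\frac12\int(F-\mathsf M)\wedge\star(F-\mathsf M),\qquad L=-\sqrt{1-|v|^2}\;W(X,\mathbf C).
$$
This is an anisotropic electromagnetic solid in the sense of Gay-Balmaz [2025, §4.3], with the remanent flux as structural tensor.

Varying the potential gives $d\star(F-\mathsf M)=0$. Varying the world-tube along $\zeta$ gives $\delta\mathsf M=-\mathbf i_\zeta d\mathsf M-d\,\mathbf i_\zeta\mathsf M$, and the second term then drops out. Hence the magnetization enters only through the pole density
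$$
q=-b\operatorname{div}\mathfrak m,\qquad \int q\,dX=0 .
$$
Let $J=(\sigma,\mathbf j)$ be the conserved current defined by $\int J^\alpha\beta_\alpha\,dx=\int q\,u^\alpha\beta_\alpha(y)\,dX$ for all 1-forms $\beta$. Let $(D,H)$ be the electric and magnetic parts of $F-\mathsf M$. With $\pi=\partial_vL$ and $S=-\partial_GL$, the equations are
$$
\dot D=\operatorname{curl}H,\quad \operatorname{div}D=0,\quad \dot H+\operatorname{curl}D=-\mathbf j,\quad \operatorname{div}H=\sigma,\tag{2.1}
$$
$$
\dot\pi-\operatorname{div}S=f+g\ \text{ in }\mathcal B,\qquad S\mathsf n=0\ \text{ on }\partial\mathcal B,\qquad f=q\,(H-\dot y\times D)(t,y).\tag{2.2}
$$
We have added an external force $g(t,X)$, which will only serve to start the rotation. Since $\mathsf M$ vanishes near the surface, the junction conditions reduce to continuity of the field and $S\mathsf n=0$.

Let $\mathsf F$ be the 2-form with electric part $H$ and magnetic part $-D$. Then (2.1) are the ordinary Maxwell equations for $\mathsf F$ with source $J$, and $f=q\,\mathsf F(\cdot,u)$. Our solutions are static in the past, with the magnetostatic field. Therefore $\mathsf F=dA$, where $A=(-\varphi,\mathbf A)=\mathsf DJ$ and
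$$
\mathsf Dh(t,x)=\int_0^\infty\frac{\sin\tau|\nabla|}{|\nabla|}\,h(t-\tau)\,d\tau=\int\frac{h(t-r,x')}{4\pi r}\,dx',\qquad r=|x-x'| .
$$
Thus (2.2) is a closed equation for $y$.

### 2.2 Estimates for the self-force

Throughout, $k=8$, and $C$ denotes constants that depend only on $\mathcal B,W,\mathfrak m$. Fix a small $\delta>0$. A motion is *admissible* if $|\dot y|<\delta$ and each $y(t,\cdot)$ is within $\delta$ of a Euclidean motion in $C^1$. The body then lies in a ball $B(z(t),r_0)$ with $|\dot z|\le\frac12$. Norms of fields are taken on $B(z(t),2r_0)$.

**Finite memory.** Let $h(t)$ be supported in $B(z(t),r_0)$. By Huygens' principle, the field $\mathsf Dh(t)$ on $B(z(t),2r_0)$ depends only on the *window* $[t-\tau_0,t]$, where $\tau_0=6r_0$. Hence
$$
\|\mathsf Dh(t)\|_{H^m}+\|\partial_{t,x}\mathsf Dh(t)\|_{H^m}\le C\sup_{\rm window}\|h\|_{H^m}.\tag{2.3}
$$
For $N=2,4$, Taylor's formula in the retardation gives
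$$
\mathsf Dh=\sum_{n<N}\frac{(-1)^n}{4\pi\,n!}\,\partial_t^n\!\int r^{n-1}h(t,x')\,dx'+\mathsf D_N\partial_t^Nh,\qquad |\mathsf D_Nh|\le C\sup_{\rm window}\|h\|_{L^2},\tag{2.4}
$$
and $\mathsf D_N$ commutes with $\partial_t$.

**Moving frames.** Let $\mathfrak g$ be the space of rigid velocity fields $V(x)=c+\theta\times x$, with size $|V|=|V(z(t))|+|\theta|$. For fixed $V$, let $\mathcal K_V$ be the time derivative in the frame carried by the flow of $V$. On the configuration and on vector-valued functions $\zeta(t,X)$ it acts by
$$
\mathcal K_Vy=\dot y-V(y),\qquad \mathcal K_V\zeta=\dot\zeta-\theta\times\zeta .
$$
On spacetime tensors it is the Lie derivative along the Killing field $\partial_t+V$, so it commutes with $\mathsf D$. We set
$$
Z_j^V=\sup_{\rm window}\sum_{i=j}^{k+1}\|\mathcal K_V^iy\|_{H^{k+1-i}},\qquad
\Pi^V_j=\sum_{\substack{l\ge2,\ i_1,\dots,i_l\ge1\\ i_1+\dots+i_l=j}}Z^V_{i_1}\cdots Z^V_{i_l}.
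$$

The linearizations of $J$ and $f$ at $y$ in a direction $\zeta$ are
$$
\int J'[\zeta]^\alpha\beta_\alpha\,dx=\int q\big(\beta(\dot\zeta)+(\zeta\cdot\nabla\beta)(u)\big)dX,\tag{2.5}
$$
$$
f'[\zeta]=q\big(\mathsf F'[\zeta](\cdot,u)+(\zeta\cdot\nabla\mathsf F)(\cdot,u)+\mathsf F(\cdot,\dot\zeta)\big),\qquad \mathsf F'[\zeta]=d\,\mathsf DJ'[\zeta].\tag{2.6}
$$
Here fields are evaluated at $(t,y)$, and spatial vectors are given zero time component. The current $J'[\zeta]$ is conserved.

**Lemma 2.1 (Derivatives of the self-force).** *Let $y$ be admissible on the window, with $\|\nabla y\|_{H^k}+\|\dot y\|_{H^k}\le C$, $|V|\le1$ and $Z_1^V\le1$. Then $\|J\|_{H^k}+\|\mathsf F\|_{H^k}\le Cb$. For $m\le k-1$ and $1\le j\le k$,*
$$
b\|J'[\zeta]\|_{H^m}+\|f'[\zeta]\|_{H^m}\le Cb^2\sup_{\rm window}\big(\|\zeta\|_{H^{m+1}}+\|\dot\zeta\|_{H^m}\big),\tag{2.7}
$$
$$
\big\|\mathcal K_V^jJ-J'[\mathcal K_V^jy]\big\|_{H^{k-j}}+\big\|\mathcal K_V^jf-f'[\mathcal K_V^jy]\big\|_{H^{k-j}}\le C\,\Pi_j^V .\tag{2.8}
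$$
*When $V=0$, we also have $\|\partial_t^j\mathbf j\|_{H^{k-j}}\le C(bZ^0_{j+1}+\Pi^0_{j+1})$ for $0\le j<k$.*

*Proof.* Let $Y$ be the configuration in the moving frame and put $Y_i=\partial_t^iY$. Then $J\circ Y$ is $q$ times a smooth function of $\nabla Y$ and $\dot Y+V(Y)$. The Eulerian space and time derivatives become $(\nabla Y)^{-\mathsf T}\nabla_X$ and $\partial_t-Y_1\cdot(\nabla Y)^{-\mathsf T}\nabla_X$.

Apply $j$ time derivatives and $m$ space derivatives to $J$. Each resulting term is a smooth coefficient times a product of derivatives of $\partial_{t,X}Y$, of total order at most $j+m$. The $j$ time derivatives appear through factors $Y_{i_1},\dots,Y_{i_l}$ with $\sum i_a=j$. The terms with $l=1$ make up $J'[Y_j]$. The Sobolev product rule
$$
H^{k-n}\cdot H^{k-n'}\subset H^{k-n-n'}\qquad(n+n'\le k)
$$
bounds these terms as in (2.7), and bounds the others by $C\Pi_j^V$.

By (2.3) the field obeys the same bounds. Composing it with $Y$ produces terms of the same form, which gives the estimates for $f$. The last assertion follows in the same way, since $\mathbf j$ contains an additional factor $\dot y$. $\blacksquare$

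### 2.3 Local theory

Put $\mathsf a=\partial_GS(X,0,\mathrm{Id})$ and $\langle\zeta\rangle=\big(\int\rho\zeta,\int\rho X\times\zeta\big)$. By (H1) and Korn's inequality,
$$
\int\mathsf a\nabla\zeta:\nabla\zeta\ge C^{-1}\|\zeta\|_{H^1}^2-C|\langle\zeta\rangle|^2 .\tag{2.9}
$$
We also use the regularity theory of the linear traction problem (Valent [1988]). If $-\operatorname{div}(\mathsf a\nabla\zeta+P)=h$ and $(\mathsf a\nabla\zeta+P)\mathsf n=0$, then for $m\ge2$
$$
\|\zeta\|_{H^m}\le C_m\big(\|h\|_{H^{m-2}}+\|P\|_{H^{m-1}}+|\langle\zeta\rangle|\big).\tag{2.10}
$$
Near a configuration rotated by $R$, these estimates are applied to $R^{-1}\zeta$.

Write $E_s=\sum_{i\le s+1}\|\partial_t^iy\|_{H^{s+1-i}}$ and $|h|_s=\sum_{i\le s}\|\partial_t^ih\|_{H^{s-i}}$.

**Proposition 2.2 (Continuation and uniqueness).** *Let $g$ be smooth. Let $y$ be a smooth solution of (2.2) on $(-\infty,t_*)$ that is static in the past, is admissible with a uniform margin, and has $E_5$ bounded. Then $y$ extends uniquely as a smooth solution beyond $t_*$.*

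*Proof.* We use the following case of Koch [1993, Theorem 1.1]. Suppose that $L$ and $h$ are smooth, that $\partial_v^2L$ is positive definite, and that $-\partial_G^2L$ satisfies Gårding's inequality on $H^1(\mathcal B)$. Then
$$
\dot\pi-\operatorname{div}S=h,\qquad S\mathsf n=0
$$
has a unique smooth local solution for smooth data compatible to all orders. The solution continues while these conditions hold uniformly and its $C^2$ norm is bounded. For admissible motions the conditions hold by (H1) and (2.9).

For $s\ge5$ and $t_1\le t\le t_1+1$ we have
$$
E_s(t)\le C_s\Big(1+E_s(t_1)+|h|_{s-1}(t_1)+\int_{t_1}^t(E_s+|h|_s)\Big),\qquad |f|_s(t)\le C_s\Big(1+\sup_{t'\le t}E_s\Big),\tag{2.11}
$$
where $C_s$ depends on $\sup E_{s-1}$. The first inequality is the usual energy estimate. One differentiates $s$ times in $t$, multiplies by $\partial_t^{s+1}y$ as in (4.11) below with $V=0$, and recovers the space derivatives by ellipticity. The second follows from the proof of Lemma 2.1. Both are linear in $E_s$ because, by the product rule, all factors but one in each term are controlled by $E_{s-1}$.

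Gronwall's inequality and induction on $s$ now show that $y$ is smooth up to $t_*$. Extend it smoothly to $y^0$. Let $y^{n+1}$ equal $y$ for $t\le t_*$ and solve the problem with $h=f[y^n]+g$ afterwards. Its data are compatible, since $h$ is the true force for $t\le t_*$.

We have $E_4(t)\le E_4(t_*)+C\int_{t_*}^tE_5$. Hence (2.11) bounds the iterates in $E_5$ on a fixed interval on which they stay admissible, and then bounds them in every $E_s$.

The difference of two iterates solves a linear equation whose coefficients are the averaged Hessian of $L$. By the energy estimate and (2.7) with $m=0$, its $H^1\times L^2$ norm is bounded by a constant times the time integral of the supremum of the previous difference. The iterates therefore converge. The same estimate gives uniqueness. $\blacksquare$

### 2.4 Equilibrium and inertia

Write $S_0=S|_{v=0}$. Let $f_0[y]=-q\nabla\varphi_0(y)$, with $-\Delta\varphi_0=\sigma$, be the self-force of a configuration at rest.

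**Lemma 2.3.** *For small $b$ there is a smooth static solution $y_0=X+O(b^2)$ in $H^{k+1}$. Near the identity it is unique up to Euclidean motions.*

*Proof.* The linear traction problem is invertible on $\{\langle\zeta\rangle=0\}$, modulo forces $\rho V(X)$ with $V\in\mathfrak g$. The remainder $S_0(X,\mathrm{Id}+\nabla\zeta)-\mathsf a\nabla\zeta$ is quadratic. By Lemma 2.1, the map $f_0:H^{k+1}\to H^{k-1}$ has size and Lipschitz constant $O(b^2)$. The contraction principle gives a locally unique $y_0$ that solves the static equation up to a force $\rho V(X)$.

Test the equation with $V(y_0)$. The static energy is Euclidean invariant, so $\int\rho V(X)\cdot V(y_0)=0$, and hence $V=0$. Elliptic regularity gives smoothness. $\blacksquare$

At $y_0$, define
$$
\mathsf K=\partial_v^2L|_{v=0}=W\,\mathrm{Id}-\Sigma,\qquad \Sigma=S_0G^{\mathsf T},\qquad \mathsf e=W+\tfrac12q\,\varphi_0(y_0).
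$$
The stress $\Sigma$ is symmetric. The number $m_0=\int\mathsf e\,dX$ is the total energy of the body and its field. We translate $y_0$ so that $\int\mathsf e\,y_0\,dX=0$.

The *inertia form* on $\mathfrak g$ is
$$
\mathbb M(U,V)=\int U\cdot\mathsf KV\,dX+\iint qq'\,\frac{U\cdot V'+(e\cdot U)(e\cdot V')}{8\pi r}\,dX\,dX' .\tag{2.12}
$$
Here unprimed and primed quantities are evaluated at $X$ and $X'$, the fields $U,V$ are composed with $y_0$, and $re=y_0-y_0'$ with $|e|=1$.

**Lemma 2.4.** *We have $\mathbb M(c+\theta\times x,\ \tilde c+\tilde\theta\times x)=m_0\,c\cdot\tilde c+\theta\cdot\mathbb I_0\tilde\theta$, where $\mathbb I_0$ is symmetric and positive definite for small $b$.*

*Proof.* Test the static equation with $(c\cdot x)V(x)$ at $x=y_0$. Since $\Sigma$ is symmetric and $e\cdot V=e\cdot V'$, we obtain
$$
\int c\cdot\Sigma V\,dX=\iint qq'\,\frac{(e\cdot c)(e\cdot V)}{8\pi r}\,dX\,dX' .
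$$
Hence $\mathbb M(c,V)=\int\mathsf e\;c\cdot V(y_0)\,dX=m_0\,c\cdot V(0)$. The remaining block $\mathbb I_0$ differs from the ordinary inertia tensor by $O(b^2)$. $\blacksquare$

The magnetic moment of the equilibrium is $\mu_0=\int q\,y_0\,dX=b\int\mathfrak m\,dX+O(b^3)$.

## 3 Energy exchange with the field in a rotating frame

The quantity $-\mathsf F(\partial_t+V,J)$ is the power that the field delivers to the current in the frame of $V$. For $V=0$ its integral is nonpositive. The next result bounds it when the frame rotates and changes in time.

**Theorem 3.1 (Bound on superradiance).** *Let $J$ be a smooth conserved current of compact support, with $\operatorname{supp}J(t)\subset B(z(t),r_0)$ and $|\dot z|\le\frac12$. Let $V_t\in\mathfrak g$ satisfy $|V_t|\le\alpha_1$ and $|\partial_tV_t|\le\alpha_2$. Then $\mathsf F=d\,\mathsf DJ$ and $K=\partial_t+V_t$ satisfy*
$$
-\iint\mathsf F(K,J)\,dx\,dt\le C(\alpha_1^2+\alpha_2)\,\|J\|^2_{L^2(\mathbb R^4)} .
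$$

*Proof.* Let $(\cdot,\cdot)$ be the spatial pairing of 1-forms and currents, and $(\!(\cdot,\cdot)\!)$ the spacetime pairing. Since $\mathbf i_K\mathsf F=\mathcal L_KA-d\,\mathbf i_KA$ and $J$ is conserved, the left side equals $-(\!(\mathcal L_KA,J)\!)$. Split $\mathsf D=\mathsf D_s+\mathsf D_r$, with kernels
$$
\mathsf D_s(t-t')=\frac{\sin(|t-t'||\nabla|)}{2|\nabla|},\qquad \mathsf D_r(t-t')=\frac{\sin((t-t')|\nabla|)}{2|\nabla|}.
$$

*(1) Symmetric part.* The Lie derivative $\mathcal L_K$ has three parts: $\partial_t$, the Lie derivative $\mathcal L_{V_t}$ with $t$ frozen, and multiplication by a term containing $\partial_tV_t$.

The first contributes zero, because $\mathsf D_s$ is symmetric. The third contributes at most $C\alpha_2\|J\|^2$, by finite memory. For the second, note that $\mathcal L_V$ is antisymmetric and commutes with $\mathsf D_s(t-t')$. Exchanging $t$ and $t'$ shows that its contribution is
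$$
-\frac12\iint\big(\mathcal L_{V_t-V_{t'}}\mathsf D_s(t-t')J(t'),\,J(t)\big)\,dt\,dt' .
$$
The integrand vanishes for $|t-t'|>\tau_0$. Otherwise it is at most $C\alpha_2\|J(t)\|_{L^2}\|J(t')\|_{L^2}$, since $\mathsf D_s(t-t')$ gains one derivative.

*(2) Radiative part.* For real $h$, define the Fourier transform on the light cone by
$$
\hat h(\eta)=(2\pi)^{-3/2}\iint e^{i|\eta|t-i\eta\cdot x}h\,dx\,dt .
$$
If $h$ is supported in the same tube as $J$, Huygens' principle gives
$$
\|\hat h\|_{L^2}^2=\iint\big(\cos((t-t')|\nabla|)h(t'),h(t)\big)_{L^2}\,dt\,dt'\le C\|h\|^2_{L^2(\mathbb R^4)} .\tag{3.1}
$$
For conserved currents $J$ and $I$, the time components and longitudinal components cancel in the Lorentz product of $\hat J$ and $\overline{\hat I}$. Only the parts $\hat J_\perp,\hat I_\perp$ orthogonal to $\eta$ remain. Consequently
$$
(\!(\partial_t\mathsf D_rJ,J)\!)=\tfrac12\|\hat J_\perp\|^2,\qquad |(\!(\mathsf D_rJ,I)\!)|\le\tfrac12\|\hat J_\perp\|\,\big\||\eta|^{-1}\hat I\big\| .
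$$
Now regard $V=V_t(x)$ as a spacetime vector field, and take
$$
I^\beta=(\mathcal L_VJ)^\beta=\partial_\alpha(V^\alpha J^\beta-J^\alpha V^\beta).
$$
This current is conserved. It is also a divergence, so (3.1) gives $\||\eta|^{-1}\hat I\|\le C\alpha_1\|J\|$. Therefore
$$
-(\!(\mathcal L_K\mathsf D_rJ,J)\!)=-\tfrac12\|\hat J_\perp\|^2+(\!(\mathsf D_rJ,I)\!)\le-\tfrac12\|\hat J_\perp\|^2+C\alpha_1\|\hat J_\perp\|\,\|J\|\le C\alpha_1^2\|J\|^2 .\qquad\blacksquare
$$

The term linear in $\alpha_1$ is absorbed by the radiated energy. This is why the estimates below reach the time $\varepsilon^{-2}$.

## 4 Long-time dynamics and the radiation torque

A configuration close to a Euclidean image of $y_0$ has a unique decomposition
$$
y=z+R(y_0+w),\qquad R\in SO(3),\qquad \int\rho\,w=0,\qquad\int\rho\,y_0\times w=0,
$$
with $w$ small. By the implicit function theorem, $z$ and $R$ are smooth functions of finitely many moments of $y$. We define
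$$
\dot R=\omega\times R,\qquad \mathbb I=R\,\mathbb I_0R^{-1},\qquad \mu=R\mu_0 .
$$

**Theorem 4.1 (Dipole braking of a relativistic elastic body).** *Assume (H1) and (H2). There is $b_0>0$ such that, for $0<b<b_0$ and $\Gamma\ge1$, there are $\varepsilon_0,c>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$, and let $g$ be smooth and supported in $-\varepsilon^{-1}\le t\le0$, with*
$$
\|\partial_t^jg\|_{H^8}\le\Gamma\varepsilon^{j+2},\qquad 0\le j\le8 .
$$
*Then (2.1)–(2.2) has a unique smooth solution on*
$$
t\le T_\varepsilon=c\,\varepsilon^{-2}\log(1/\varepsilon)
$$
*that coincides with the equilibrium for $t\le-\varepsilon^{-1}$. On this interval,*
$$
|\dot z|+|\omega|=O(\varepsilon),\qquad \|\partial_t^iw\|_{H^{9-i}}=O(\varepsilon^{i+2})\quad(0\le i\le3),
$$
*and*
$$
m_0\ddot z=\int g\,dX+O(\varepsilon^4),\qquad
\frac{d}{dt}(\mathbb I\omega)=\frac1{6\pi}\,\mu\times\dddot\mu+\int Ry_0\times g\,dX+O(\varepsilon^4).\tag{4.1}
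$$
*The implied constants are independent of $\varepsilon$ and $t$.*

For $t\ge0$ the force vanishes, so these are exact solutions of the isolated system. Remark 5.2 shows that every initial spin can be reached.

**Setting of the proof.** Write $y_j=\partial_t^jy$ and
$$
Z_j(t)=\varepsilon^j+\sup_{t'\le t}\sum_{i=j}^{k+1}\|y_i(t')\|_{H^{k+1-i}},\qquad \mathcal N=Z_k+\varepsilon^6 .
$$
Let $\Pi_j$ be formed from the $Z_i$ as in §2.2. We assume that the solution exists on $(-\infty,t_*)$, where $t_*\le T_\varepsilon$, and that on this interval
$$
\|w\|_{H^{k+1}}\le\varepsilon,\qquad Z_1\le\Lambda\varepsilon,\qquad Z_k\le\varepsilon^5 .\tag{4.2}
$$
The constant $\Lambda$ will be chosen in §4.4, where we improve these three bounds.

Constants in $\lesssim$ and $O(\cdot)$ may depend on $\Gamma$ and $\Lambda$, while $C$ does not. We first take $b$ small in terms of $C$, and then $\varepsilon$ small. Since $Z_j$ decreases with $j$, we have $\varepsilon Z_j+\varepsilon^j\lesssim\Pi_j$ for $j\ge2$. Moreover, any product of two or more $Z_i$ of total order at least $j$ is $O(\Pi_j)$.

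### 4.1 Slow variation of the lower derivatives

For fixed $V\in\mathfrak g$, the Euclidean invariance of $L$ and the identity $\mathbf i_V\mathsf F=\mathcal L_VA-d\,\mathbf i_VA$ give the balance law
$$
\frac d{dt}\Big(\int V(y)\cdot\pi\,dX+\int\sigma\,V\cdot\mathbf A\,dx\Big)=(\mathcal L_VA,J)+\int V(y)\cdot g\,dX .\tag{4.3}
$$
Insert the expansion (2.4) into $(\mathcal L_VA,J)$. The term $n=0$ vanishes, because the Coulomb operator is symmetric and commutes with the antisymmetric operator $\mathcal L_V$.

Put $d=\int q\,y\,dX$. Since $\int\sigma=0$ and $\int\mathbf j=\dot d$, the term $n=1$ of $A$ is the uniform vector potential $-\ddot d/4\pi$. Hence
$$
(\mathcal L_VA,J)=\frac1{4\pi}\,\theta\cdot(\ddot d\times\dot d)-(\mathsf D_2\ddot J,\mathcal L_VJ).\tag{4.4}
$$

**Proposition 4.2.** *Under (4.2),*
$$
Z_j\lesssim Z_k+\varepsilon^j\quad(1\le j\le k),\qquad |\langle R^{-1}y_k\rangle|\le Cb^2Z_k+O(\varepsilon\mathcal N).\tag{4.5}
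$$

*Proof.* *(1) Rigid moments.* Let $2\le j\le k$ and $|V|\le1$, and differentiate (4.3) $j-2$ times. The function $L$ is even in $v$, so $\pi$ is $\dot y$ multiplied by a smooth matrix, which is within $Cb^2+O(\varepsilon)$ of $\rho\,\mathrm{Id}$. The first term on the left therefore gives $\int\rho V(y)\cdot y_j$, up to $Cb^2Z_j+O(\Pi_j)$.

All other terms are bounded by $Cb^2Z_j+O(\Pi_j)$. For the second term on the left, this follows from the estimate for $\mathbf j$ in Lemma 2.1. On the right, it follows from (4.4), (2.7), (2.8) and the hypothesis on $g$. Thus
$$
|\langle R^{-1}y_j\rangle|\le Cb^2Z_j+O(\Pi_j),\qquad 2\le j\le k .\tag{4.6}
$$

*(2) Elliptic estimate.* Let $2\le j\le k-1$, and differentiate (2.2) $j$ times. In $H^{k-j}$, the tensor $R^{-1}\partial_t^jS$ differs from $\mathsf a\nabla(R^{-1}y_j)$ by at most $Cb^2Z_j+O(\Pi_j)$. In $H^{k-1-j}$ we have
$$
\|\partial_t^j(f+g)\|\le Cb^2Z_j+O(\Pi_j),\qquad\|\partial_t^{j+1}\pi\|\le CZ_{j+1}+O(\Pi_j).
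$$
Apply (2.10) and (4.6), take the supremum in time, and absorb $Cb^2Z_j$. This gives $Z_j\lesssim Z_{j+1}+\Pi_j$, and hence
$$
Z_j\lesssim Z_k+\sum_{i=j}^{k-1}\Pi_i .
$$

*(3) Induction.* The first bound in (4.5) holds for $j=1$ by (4.2). Suppose it holds for all indices below $j$, and consider a product in $\Pi_i$ with $i\ge j$. If one of its factors has index at least $j$, the product is $O(\varepsilon Z_j)$ and can be absorbed. Otherwise the induction hypothesis bounds it by $O(Z_k+\varepsilon^j)$.

This proves the first bound. It implies $\Pi_k\lesssim\varepsilon\mathcal N$, so (4.6) gives the second. $\blacksquare$

In particular, $Z_j\lesssim\varepsilon^j$ for $j\le5$. Hence $|\partial_t^jz|+|\partial_t^jR|\lesssim\varepsilon^j$ for $1\le j\le5$.

**Proposition 4.3.** *Under (4.2), $\|\partial_t^iw\|_{H^{k+1-i}}\lesssim\varepsilon^{i+2}$ for $0\le i\le3$.*

*Proof.* Write $f=f_0[y]+f_2$, where
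$$
f_2=q\big(-\nabla(\varphi-\varphi_0)-\dot{\mathbf A}+\dot y\times\operatorname{curl}\mathbf A\big)(t,y).
$$
We have $\varphi-\varphi_0=\mathsf D_2\ddot\sigma$ and $\Delta(\varphi-\varphi_0)=\ddot\varphi$. Interior elliptic regularity, (2.3) and Lemma 2.1 give $\|\partial_t^if_2\|_{H^{k-1-i}}\lesssim\varepsilon^{i+2}$. The same bound holds for $g$ and $\dot\pi$. Since $S$ is even in $v$, we also have $\|\partial_t^i(S-S_0)\|_{H^{k-i}}\lesssim\varepsilon^{i+2}$.

By Euclidean invariance, $Y=y_0+w$ solves
$$
-\operatorname{div}\big(S_0(\nabla Y)+P\big)-f_0[Y]=h,\qquad\big(S_0(\nabla Y)+P\big)\mathsf n=0,
$$
where $P=R^{-1}(S-S_0)$ and $h=R^{-1}(f_2+g-\dot\pi)$ obey the bounds just stated.

Subtract the equation for $y_0$. Along the segment from $y_0$ to $Y$, the linearized static operator differs from the one in (2.10) by at most $Cb^2+O(\varepsilon)$, by (2.7). The constraints on $w$ give $|\langle w\rangle|\le Cb^2\|w\|_{L^2}$. Thus (2.10) proves the case $i=0$.

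For $i\ge1$, differentiate the equation $i$ times and argue in the same way. By induction, the terms containing two or more time derivatives of $w$ as separate factors are $O(\varepsilon^{i+4})$. $\blacksquare$

### 4.2 Energy estimate at the highest order

The instantaneous rigid velocity of the body is $V_t(x)=\dot z+\omega\times(x-z)$. It satisfies
$$
|V_t|\lesssim\varepsilon,\qquad|\partial_tV_t|\lesssim\varepsilon^2,\qquad\dot y-V_t(y)=R\dot w .\tag{4.7}
$$
We differentiate the equations in the frame of a *fixed* $V$, which is an exact symmetry, and only afterwards set $V=V_t$.

**Proposition 4.4.** *Under (4.2), $\displaystyle\mathcal N(t)^2\lesssim\varepsilon^{12}+\varepsilon^2\int_{-1/\varepsilon}^t\mathcal N^2\,dt'$.*

*Proof.* *(1) Bounds in the frozen frame.* Fix $t$ and take $V=V_t$. At a time $t'$ in the window,
$$
\mathcal K_Vy=R\dot w+(V_{t'}-V_t)(y)=O(\varepsilon^2)\quad\text{in }H^k .
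$$
Moreover, $\mathcal K_V^iy=(\partial_t-\theta\times)^{i-1}(\dot y-V(y))$. Expanding this expression and using (4.5), we find
$$
Z_1^V\lesssim\varepsilon^2,\qquad Z_j^V\lesssim Z_k+\varepsilon^j,\qquad\Pi_k^V\lesssim\varepsilon^2\mathcal N .\tag{4.8}
$$
Put $\zeta=\mathcal K_V^ky$. The same expansion gives
$$
\|\zeta-y_k\|_{H^1}+\|\dot\zeta-y_{k+1}\|_{L^2}\lesssim\varepsilon\mathcal N .\tag{4.9}
$$
Differentiation with respect to $V$ lowers the order by one:
$$
\|\partial_V\mathcal K_V^iy\|_{H^{k+2-i}}\lesssim Z_k+\varepsilon^{i-1},\qquad 1\le i\le k+1 .\tag{4.10}
$$

*(2) Elastic energy.* For any fixed $V$, the configuration $Y$ in the moving frame is governed by the autonomous Lagrangian $L_V=L(X,\dot Y+V(Y),\nabla Y)$. Write
$$
p=(p',p''),\qquad p'=\dot Y,\qquad p''=(Y,\nabla Y),\qquad p_j=\partial_t^jp .
$$
Then $\partial_t^k(\partial_pL_V)=\mathsf Hp_k+\mathsf r$. Here $\mathsf H$ is the Hessian of $L_V$, and $\mathsf r$ consists of products of at least two of $p_1,\dots,p_{k-1}$, of total order $k$. Denote the diagonal blocks of $\mathsf H$ by $\mathsf H',\mathsf H''$, and the $p''$ component of $\mathsf r$ by $\mathsf r''$. Define
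$$
\mathcal E_0(t,V)=\int\Big(\tfrac12\mathsf H'(p_k',p_k')-\tfrac12\mathsf H''(p_k'',p_k'')-\mathsf r''\cdot p_k''\Big)dX .
$$
Differentiate the weak form of (2.2) $k$ times and test it with $p_k'$. The off-diagonal terms containing $\partial_tp_k''$ cancel by the symmetry of $\mathsf H$. We obtain
$$
\partial_t\mathcal E_0=\int\mathcal K_V^k(f+g)\cdot\mathcal K_V\zeta\,dX+O\big(\|\partial_t\mathsf H\|_{L^\infty}\|p_k\|_{L^2}^2+\|\partial_t\mathsf r\|_{L^2}\|p_k\|_{L^2}\big).\tag{4.11}
$$

Now set $V=V_t$. By (4.8), $\|\partial_t\mathsf H\|_{L^\infty}\lesssim\varepsilon^2$. The term $\partial_t\mathsf r$ consists of products of at least two of $p_1,\dots,p_k$, of total order $k+1$, with $p_i\in H^{k-i}$. Such products lie in $L^2$ by Sobolev's inequality, and (4.8) gives $\|\mathsf r\|_{L^2}+\|\partial_t\mathsf r\|_{L^2}\lesssim\varepsilon^2\mathcal N$. Finally $\mathcal K_V^kg=O(\varepsilon^{10})$. Using (2.8), we conclude that
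$$
\partial_t\mathcal E_0=\int f'[\zeta]\cdot\mathcal K_V\zeta\,dX+O(\varepsilon^2\mathcal N^2).
$$

*(3) Local terms of the self-force.* Let $K=\partial_t+V$, and let $\mathsf E$ be the spatial part of $\mathsf F(\cdot,K)$. We have $u=K(y)+R\dot w$ and $\mathsf F(\mathcal K_V\zeta,\dot\zeta)=\mathsf F(\mathcal K_V\zeta,\theta\times\zeta)$. Hence the last two terms in (2.6) contribute
$$
\int q\;\mathcal K_V\zeta\cdot(\zeta\cdot\nabla)\mathsf E\,dX+O(\varepsilon^2\mathcal N^2).
$$
By Lemma 2.1 and (4.8), $\mathcal L_K\mathsf F=O(\varepsilon^2)$ in $H^{k-1}$. Since $d\,\mathbf i_K\mathsf F=\mathcal L_K\mathsf F$, the antisymmetric part of $\nabla\mathsf E$ is $O(\varepsilon^2)$. The time derivative of $\nabla\mathsf E(t,y)$ in the moving frame is also $O(\varepsilon^2)$. The displayed integral is thus a time derivative, up to $O(\varepsilon^2\mathcal N^2)$. Accordingly we set
$$
\mathcal E(t,V)=\mathcal E_0(t,V)-\tfrac12\int q\;\zeta\cdot(\zeta\cdot\nabla)\mathsf E\,dX .
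$$

*(4) Change of the frame.* By (4.10), $|\partial_V\mathcal E|\lesssim\mathcal N^2$ at $V=V_t$. Together with (4.7), this gives
$$
\frac d{dt}\mathcal E(t,V_t)=\int q\,\mathsf F'[\zeta](\mathcal K_V\zeta,u)\,dX+O(\varepsilon^2\mathcal N^2).
$$
The function $\zeta$ still depends on the time at which $V$ was frozen. To remove this dependence, define $\xi(t')=(\mathcal K_V^ky)(t')|_{V=V_{t'}}$. By (4.7) and (4.10), on the window
$$
\|\zeta-\xi\|_{H^1}+\|\dot\zeta-\dot\xi\|_{L^2}\lesssim\varepsilon^2\mathcal N .
$$
By (2.7) we may therefore replace $\zeta$ by $\xi$ in the last integral.

*(5) Work of the retarded field.* Write $J'=J'[\xi]$, $\mathsf F'=\mathsf F'[\xi]$ and $K=\partial_t+V_t$. Apply (2.5) with $\beta=\mathsf F'(K,\cdot)$, and use $K(y)=u-R\dot w$. This gives
$$
\int\mathsf F'(K,J')\,dx=-\int q\,\mathsf F'(\dot\xi-\omega\times\xi,u)\,dX-\int q\big(\mathsf F'(R\dot w,\dot\xi)+(\xi\cdot\nabla\mathsf F')(R\dot w,u)\big)dX .
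$$
After one integration by parts, the last integral is $O(\varepsilon^3\mathcal N^2)$. Hence
$$
\frac d{dt}\mathcal E(t,V_t)=-\int\mathsf F'(K,J')\,dx+O(\varepsilon^2\mathcal N^2).
$$

Integrate this identity up to time $t$. Let $\phi$ be a smooth cutoff in time, equal to $1$ before $t-1$ and to $0$ after $t$. Theorem 3.1 applies to the conserved current $J'[\phi\xi]$, with $\alpha_1^2+\alpha_2\lesssim\varepsilon^2$. Because the field is retarded, the cutoff changes the integrand only on $[t-1,t]$. There both integrands are at most $Cb^2\mathcal N(t)^2$, by (2.3), (2.7) and (4.9). Since $\mathcal E$ vanishes in the past,
$$
\mathcal E(t,V_t)\le Cb^2\mathcal N(t)^2+O\Big(\varepsilon^2\int_{-1/\varepsilon}^t\mathcal N^2\,dt'\Big).\tag{4.12}
$$

*(6) Coercivity.* Up to $Cb^2+O(\varepsilon)$, the form $\mathsf H'$ is $\rho\,\mathrm{Id}$ and $-\mathsf H''$ is the rotated tensor $\mathsf a$. Combining (2.9), (4.9) and the second bound in (4.5), we get
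$$
\mathcal E(t,V_t)\ge C^{-1}\big(\|y_k\|_{H^1}^2+\|y_{k+1}\|_{L^2}^2\big)-Cb^2\mathcal N^2-O(\varepsilon\mathcal N^2).
$$
Combine this with (4.12), take the supremum over earlier times, and absorb the terms with $b^2$ and $\varepsilon$. $\blacksquare$

### 4.3 The radiation torque

**Proposition 4.5.** *Under (4.2), the equations (4.1) hold.*

*Proof.* *(1) Expansion of the balance law.* Take $|V|\le1$ and use (2.4) with $N=4$ in (4.3). By Lemma 2.1, $\partial_t^jJ=O(\varepsilon^j)$ and $\partial_t^j\mathbf j=O(\varepsilon^{j+1})$ in $L^2$, for $j\le4$. The remainder is therefore $O(\varepsilon^4)$, and so are the contributions of $\mathbf A$ with $n=2,3$. The terms $n=0,1$ were computed in §4.1.

The term $n=2$ of $\varphi$ contributes
$$
\frac1{8\pi}\iint r\,\ddot\sigma(x')\,\mathcal L_V\sigma(x)=\frac d{dt}\,\frac1{8\pi}\iint r\,\dot\sigma(x')\,\mathcal L_V\sigma(x),
$$
because $\iint r\,\dot\sigma(x')\,\mathcal L_V\dot\sigma(x)=0$ by antisymmetry. The term $n=3$ of $\varphi$ is $x\cdot\dddot d/12\pi$ plus a function of $t$. It contributes $-\theta\cdot(d\times\dddot d)/12\pi$.

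Define
$$
\mathbf L(V)=\int V(y)\cdot\pi\,dX+\int\sigma\,V\cdot\Big(\mathbf A+\frac{\ddot d}{4\pi}\Big)dx-\frac1{8\pi}\iint r\,\dot\sigma(x')\,\mathcal L_V\sigma(x).
$$
We have $\int\sigma V\,dx=\theta\times d$ and $\frac d{dt}(d\times\ddot d)=\dot d\times\ddot d+d\times\dddot d$. Since $\frac1{4\pi}-\frac1{12\pi}=\frac1{6\pi}$, it follows that
$$
\frac d{dt}\mathbf L(V)=\frac1{6\pi}\,\theta\cdot(d\times\dddot d)+\int V(y)\cdot g\,dX+O(\varepsilon^4).\tag{4.13}
$$
By Proposition 4.3, we may replace $d$ by $\mu$ and $y$ by $z+Ry_0$ on the right.

*(2) Identification of the momenta.* Use (2.4) with $N=2$, the identities $\dot\sigma=-\operatorname{div}\mathbf j$ and $\mathcal L_V\sigma=\operatorname{div}(\sigma V)$, and integrate by parts. With $re=y-y'$, we obtain
$$
\mathbf L(V)=\int V(y)\cdot\pi\,dX+\iint qq'\,\frac{V(y)\cdot\dot y'+(e\cdot V(y))(e\cdot\dot y')}{8\pi r}\,dX\,dX'+\int\sigma\,V\cdot\mathsf D_2\partial_t^2\mathbf j\,dx .
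$$
Substitute $y=z+R(y_0+w)$ and $\dot y=V_t(y)+R\dot w$. The leading part is the form (2.12), transported by $(z,R)$ and evaluated on $(V,V_t)$. Every other term contains one of the following: $\dot w$, the product of $w$ and a velocity, three velocities, or $\partial_t^2\mathbf j$. By Propositions 4.2 and 4.3, these terms are $O(\varepsilon^3)$ and their time derivatives are $O(\varepsilon^4)$.

Define $\mathbf p$ and $\mathbf s$ by $\mathbf L(c+\theta\times(x-z))=c\cdot\mathbf p+\theta\cdot\mathbf s$. Lemma 2.4 gives
$$
\mathbf p=m_0\dot z+O(\varepsilon^3),\qquad\mathbf s=\mathbb I\omega+O(\varepsilon^3),
$$
and the time derivatives of the errors are $O(\varepsilon^4)$. The motion of the centre adds $-\dot z\times\mathbf p$ to $\dot{\mathbf s}$, and this is $O(\varepsilon^4)$. Now (4.13) gives (4.1). $\blacksquare$

### 4.4 Proof of Theorem 4.1

We improve the three bounds in (4.2). Proposition 4.3 gives $\|w\|_{H^{k+1}}\lesssim\varepsilon^2$, which improves the first.

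For the second, multiply the angular equation in (4.1) by $\omega$ and use $\dot\mu=\omega\times\mu$. This gives
$$
\frac d{dt}\Big(\frac12\,\omega\cdot\mathbb I\omega-\frac{\dot\mu\cdot\ddot\mu}{6\pi}\Big)=-\frac{|\ddot\mu|^2}{6\pi}+\omega\cdot\int Ry_0\times g\,dX+O(\varepsilon^5).\tag{4.14}
$$
The force has size at most $C\Gamma\varepsilon^2$ and acts for a time $\varepsilon^{-1}$. For $c\le1$, integration therefore gives
$$
\sup|\omega|^2\le C\Gamma\varepsilon\sup|\omega|+O\big(\varepsilon^3\log(1/\varepsilon)\big).
$$
Similarly, the first equation in (4.1) gives $|\dot z|\le C\Gamma\varepsilon+O(\varepsilon^2\log(1/\varepsilon))$. Since $\dot y=V_t(y)+R\dot w$ and $Z_2\lesssim\varepsilon^2$, we obtain $Z_1\le C\Gamma\varepsilon$ for small $\varepsilon$. This constant $C$ does not depend on $\Lambda$, so the choice $\Lambda=2C\Gamma$ improves the second bound.

For the third, Proposition 4.4 and Gronwall's inequality give
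$$
\mathcal N(t)\lesssim\varepsilon^6\exp\big(C'\varepsilon^2(t+\varepsilon^{-1})\big),
$$
with $C'\ge1$ depending only on the body and $\Gamma$. With $c=1/(2C')$, we get $Z_k\lesssim\varepsilon^{11/2}$ for $t\le T_\varepsilon$.

The bounds (4.2) hold strictly for $t\le-\varepsilon^{-1}$. By continuity and Proposition 2.2, the solution exists, is unique, and satisfies them up to $T_\varepsilon$. Propositions 4.3 and 4.5 give the remaining assertions. $\blacksquare$

## 5 The oblique rotator

Suppose that $\mathcal B$, $W$ and $\mathfrak m$ are invariant under rotations about an axis, and that $\int\mathfrak m\neq0$. By the uniqueness in Lemma 2.3, the equilibrium has the same symmetry. For small $b$, the moment $\mu_0$ is then nonzero and lies along the axis, and $\mathbb I_0$ acts as a scalar $I_\perp$ on the orthogonal plane. Put
$$
n=\frac{\mu}{|\mu|},\qquad\boldsymbol\nu=\frac{\mathbb I\omega}{I_\perp},\qquad\kappa=\frac{|\mu_0|^2}{6\pi I_\perp}.
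$$
Then $\dot n=\boldsymbol\nu\times n$. Thus $\nu=|\boldsymbol\nu|$ is the frequency at which the magnetic axis sweeps around the angular momentum. Let $\chi$ be the angle between $n$ and $\boldsymbol\nu$, and let $\nu_0,\chi_0$ be the values at $t=0$.

**Corollary 5.1 (Spin-down and alignment).** *Consider a solution from Theorem 4.1 with $\nu_0\ge\varepsilon/\Gamma$. Fix $T>0$ and put $\gamma=2\kappa\nu_0^2\cos^2\chi_0$. For small $\varepsilon$ and $0\le t\le T\varepsilon^{-2}$,*
$$
\nu(t)=\nu_0\Big(1+2\kappa\nu_0^2\sin^2\chi_0\int_0^te^{-\gamma s}ds\Big)^{-1/2}+O(\varepsilon^2),\qquad
\sin^2\chi(t)=e^{-\gamma t}\sin^2\chi_0+O(\varepsilon).
$$
*The direction of $\boldsymbol\nu$ changes by $O(\varepsilon)$.*

*Proof.* For $t\ge0$, (4.1) reads $\dot{\boldsymbol\nu}=\kappa\,n\times\dddot n+O(\varepsilon^4)$. Hence $\frac d{dt}(\boldsymbol\nu\cdot n)=O(\varepsilon^4)$, and so $\boldsymbol\nu\cdot n=\nu_\parallel+O(\varepsilon^2)$ with $\nu_\parallel=\nu_0\cos\chi_0$.

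Since $\dot{\boldsymbol\nu}=O(\varepsilon^3)$, we have $\ddot n=\boldsymbol\nu\times\dot n+O(\varepsilon^3)$. It follows that $\dot n\times\ddot n=|\boldsymbol\nu\times n|^2\boldsymbol\nu+O(\varepsilon^4)$. The vector $\tilde{\boldsymbol\nu}=\boldsymbol\nu-\kappa\,n\times\ddot n=\boldsymbol\nu+O(\varepsilon^2)$ therefore satisfies
$$
\frac{d\tilde{\boldsymbol\nu}}{dt}=-\kappa\big(|\tilde{\boldsymbol\nu}|^2-\nu_\parallel^2\big)\tilde{\boldsymbol\nu}+O(\varepsilon^4).
$$
In the variables $\tilde{\boldsymbol\nu}/\varepsilon$ and $\varepsilon^2t$, this is an $O(\varepsilon)$ perturbation of a smooth equation on a bounded interval. So $\boldsymbol\nu$ stays within $O(\varepsilon^2)$ of the unperturbed solution.

That solution has constant direction. With $\sin^2\chi=1-\nu_\parallel^2/\nu^2$, it satisfies $\frac d{dt}\nu^{-2}=2\kappa\sin^2\chi$, which is (1.1). Hence $\frac d{dt}\sin^2\chi=-\gamma\sin^2\chi$, and integration gives both formulas. $\blacksquare$

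For an orthogonal rotator this gives $\nu\simeq\nu_0(1+2\kappa\nu_0^2t)^{-1/2}$, the law with braking index three.

**Remark 5.2 (Every initial spin occurs).** Let the body be arbitrary and let $\Omega_*\in\mathbb R^3$. Choose a smooth path $\bar R(s)\in SO(3)$, $-1\le s\le0$, equal to the identity near $s=-1$. Near $s=0$, let it be a free Euler motion for $\mathbb I_0$, with body angular velocity $\Omega_*$ at $s=0$. Let $\bar y_0$ be the $\rho$-average of $y_0$, and set
$$
g=\varepsilon^2\rho\;a(\varepsilon t)\times\bar R(\varepsilon t)(y_0-\bar y_0).
$$
The ordinary inertia tensor is invertible, so we can choose $a(s)$ to produce the torque that $\bar R$ requires. This $a$ is supported in $(-1,0)$, and $g$ satisfies the hypothesis of Theorem 4.1. In the time $s=\varepsilon t$, (4.1) is an $O(\varepsilon)$ perturbation of the equation solved by $\bar R$. Hence $R^{-1}\omega=\varepsilon\Omega_*+O(\varepsilon^2)$ at $t=0$.

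## 6 Conclusion

We have shown that the equations of a relativistic magnetized solid have smooth solutions throughout the period in which radiation brakes their rotation, and that these solutions obey the dipole torque law. Near-rigidity of the motion is a consequence of the equations here, and the effective mass and inertia are computed from the same action. For bodies without symmetry, (4.1) describes braking together with precession, and (4.14) gives the Larmor loss of rotational energy.

The theorem concerns flat spacetime, a vacuum exterior, a weak magnetization vanishing near the surface, and a gentle spin-up. Self-gravity and a plasma magnetosphere, both important for real neutron stars, are not covered.
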